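\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}

\title{Reconstructing maps out of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine what a finite presentation can say about a smooth action on the sphere $S^n$, $n\geqslant 2$. A conjugation invariant set of tuples of diffeomorphisms is the set of values of marked elements of some finitely presented group, over all its smooth actions with non-abelian image, if and only if it is effectively analytic. In particular, finitely many relations suffice to reconstruct any computable diffeomorphism up to smooth conjugacy, and the existence of a non-abelian smooth action is a $\Sigma^1_1$-complete property of finite presentations. We also find all the critical regularities for non-abelian actions of finitely presented groups on $S^n$: the finite ones are exactly the numbers $r\geqslant 1$ that are lower limits of computable sequences of rationals.
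\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
How much does an abstract group know about its actions on a manifold? The full diffeomorphism group knows both the manifold and the regularity, by a theorem of Filipkiewicz~\cite{Fil}. Its first order theory already knows them, by work of Kim, Koberda and de la Nuez Gonz\'alez~\cite{KKN}.

A finitely generated group can also know a great deal. Kim and Koberda~\cite{KK} found, for each $r\geqslant1$, a finitely generated group of $C^r$ diffeomorphisms of the circle with no faithful action of higher regularity. Mann and Wolff~\cite{MW} explained this by a reconstruction principle: any homeomorphism of the circle can be recovered from a suitable finitely generated group containing it. They proposed to look for such rigidity in higher dimension. Escayola and Nyberg-Brodda~\cite{ENB} recently obtained finitely generated groups of every critical regularity on spheres and projective spaces.

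The reconstruction in \cite{MW} inspects a map at every point and every scale, and uses a new relation each time. Finitely presented groups, which are the ones that govern foliated bundles over closed manifolds, cannot do this directly. Since there are only countably many of them, they cannot recover every map or every regularity either. We show that on spheres of dimension at least two, the only restrictions are those that come from computability.

\subsection{Results}
Fix $n\geqslant 2$ and put $G=\Diff^\infty_+(S^n)$. All actions preserve orientation. An action is \emph{non-abelian} if its image is. For non-integer $s$, the class $C^s$ is the usual H\"older class.

\subsection*{First result: reconstruction from finitely many relations}

\begin{definition}
A group $\Gamma$ with marked elements $\gamma_1,\dots,\gamma_p$ \emph{reconstructs} a set $A\subset G^p$ if
\[ A=\{(\phi(\gamma_1),\dots,\phi(\gamma_p))\mid \phi\colon\Gamma\to G \text{ a non-abelian action}\}. \]
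\end{definition}

Such a set is invariant under simultaneous conjugation by $\Diff^\infty(S^n)$. When $\Gamma$ is finitely presented there is a second necessary condition. Code a continuous map $f\colon S^n\to\R^{n+1}$ by the set of pairs $(z,\Omega)$, where $z\in S^n$ is a rational point and $\Omega$ is a rational open box containing $f(z)$. A set of tuples of maps is \emph{effectively analytic} if its set of codes is $\Sigma^1_1$. This means that it is defined by an arithmetical condition preceded by existential quantifiers over sets of integers; see~\cite{Mos}. Membership in $G$, composition, and being the time one map of a given smooth vector field are all arithmetical in the codes. So a set reconstructed by a finitely presented group is effectively analytic. Our main result is the converse.

\begin{theorem}[Reconstruction]\label{thm:main}
A conjugation invariant subset of $G^p$ is reconstructed by a finitely presented group if and only if it is effectively analytic.
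\end{theorem}

This is a statement of the same type as Higman's embedding theorem, or Matiyasevich's description of Diophantine sets. It applies, for instance, to the diffeomorphisms that preserve a smooth volume form, to the pairs of diffeomorphisms that are topologically conjugate, and to the set of all smooth actions of any finitely generated, recursively presented group. It also applies to single conjugacy classes. Call a continuous map \emph{computable} if an algorithm evaluates it to any requested precision.

\begin{corollary}\label{cor:single}
Let $f_1,\dots,f_p\in G$ be computable. There are a finitely presented group $\Gamma$ and $\gamma_1,\dots,\gamma_p\in\Gamma$ such that $\Gamma$ has a non-abelian smooth action on $S^n$, and every such action is smoothly conjugate to one in which $\gamma_i$ acts as $f_i$ for all $i$.
\end{corollary}

Two earlier lines of work are close in spirit. Calegari~\cite{Cal} studied the rotation numbers that group relations can force on a homeomorphism of the circle. The papers \cite{KN,KKN} interpret second order arithmetic in groups of homeomorphisms and diffeomorphisms, using formulas with alternating quantifiers. A presentation gives us only equations and existential quantifiers.

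\subsection*{Application: which groups act?}
A broad aim of the Zimmer program is to decide from the algebra of a group whether it acts on a given manifold. In full generality this problem is as hard as it could be.

\begin{corollary}\label{cor:complete}
The set of finite presentations of groups that have a non-abelian smooth action on $S^n$ is $\Sigma^1_1$-complete. In particular, no arithmetical or hyperarithmetical criterion characterizes these groups. Moreover, some finitely presented group has non-abelian $C^s$ actions on $S^n$ for all finite $s$, and has no non-abelian smooth action.
\end{corollary}

\subsection*{Second result: critical regularity}
Part of the construction works in finite regularity, and gives the following.

\begin{theorem}[Prescribed regularity]\label{thm:reg}
Let $w\colon\R\to\R$ be a computable $C^1$ function with support in $(-1,1)$. There is a finitely presented group which, for each $s\in[1,\infty]$, has a non-abelian $C^s$ action on $S^n$ if and only if $w$ is of class $C^s$.
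\end{theorem}

For a group $\Gamma$ with a non-abelian $C^1$ action on $S^n$, let $\mathrm{crit}(\Gamma)$ be the supremum of the regularities of its non-abelian actions on $S^n$.

\begin{corollary}\label{cor:spectrum}
A real number $r\geqslant1$ equals $\mathrm{crit}(\Gamma)$ for some finitely presented $\Gamma$ if and only if it is the lower limit of a computable sequence of rationals. If $r$ is computable, $\Gamma$ can be chosen so that the supremum is attained.
\end{corollary}

\subsection*{Ingredients}
Mann and Wolff detect the support of a map by asking whether it commutes with its conjugates under strong contractions. In Section~\ref{sec:supports} we prove a projective version of this test, and derive the infinitely many relations it needs from finitely many. Its equations have projective maps as coefficients. Section~\ref{sec:groups} removes the coefficients, using the rigidity of $\SL_{n+1}(\Z)$ in the same way as~\cite{ENB}. In Section~\ref{sec:functions} we use shears to express polynomial equations between functions of one variable, and use these to run programs. In Section~\ref{sec:main} we let a program inspect an arbitrary diffeomorphism.

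\subsection*{Faithful actions and other manifolds}
The groups in \cite{KK,MW,ENB} act faithfully. Our theorems constrain all non-abelian actions, but we do not claim that the actions we construct are faithful. In Corollary~\ref{cor:single} they cannot always be, because computable diffeomorphisms may generate a group that is not recursively presented. (Take a bump $u$ with disjoint translates $t^kut^{-k}$, and let $v$ have a very small bump failing to commute with $t^kut^{-k}$ exactly when the $k$-th Turing machine halts.) We do not know whether the groups in Corollary~\ref{cor:spectrum} can be made to act faithfully. Our proofs do not cover the circle, where there are no shears, nor manifolds without a rigid projective action.

\section{Recognizing supports with finitely many relations}\label{sec:supports}

View $S^n$ as the space of rays in $\R^{n+1}=\{(x,x_0)\mid x\in\R^n,\ x_0\in\R\}$, and identify $\R^n$ with the hemisphere $\{x_0>0\}$ by $x\mapsto(x,1)$. Let $B_r\subset\R^n$ be the closed ball of radius $r$ about $0$. The sphere is the union of the two \emph{caps} $\pm B_1$, where the sign denotes the antipodal map, and the open \emph{band} $\{|x|>|x_0|\}$.

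Let $L$ be the group generated by the squares of the rational matrices of size $n+1$ and positive determinant. It contains $\SL_{n+1}(\Q)$ and the diagonal matrices whose entries are squares. A \emph{system} is a finite set of group equations in finitely many unknowns, with coefficients in $L$. A \emph{$C^s$ solution} is a solution in $\Diff^s_+(S^n)$.

The first lemma adapts the mechanism behind the finite presentation of Thompson's group $F$.

\begin{lemma}\label{lem:finite}
Let $B\subset S^n$ be a smooth closed ball, and let $\gamma_1,\dots,\gamma_m\in L$ map $B$ into its interior. There are a system with unknowns $a,v_1,\dots,v_m$ and a finite set of words $\cH$ such that:
\begin{enumerate}
\item the equations formally imply that $\gamma a\gamma^{-1}\in\langle\cH\rangle$ for every nonempty positive word $\gamma$ in the $\gamma_i$;
\item every $a\in G$ supported in $B$ is part of a smooth solution in which all the words of $\cH$ are supported in $B$.
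\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cH'$ consist of the words $\gamma_ia\gamma_i^{-1}$ and $\gamma_iv_j\gamma_i^{-1}$, and put $\cH=\cH'\cup\{v_1,\dots,v_m\}$. The equations say that each $\gamma_i^{-1}v_i$ commutes with $\cH'$. Conjugation by $\gamma_i$ sends $v_j$ into $\cH'$, and agrees on $\cH'$ with conjugation by $v_i$. So it sends $\langle\cH\rangle$ into itself, which gives (1). For (2), take a closed ball $B'$ in the interior of $B$ containing all the $\gamma_i(B)$. By the disc theorem there is $v_i\in G$ supported in $B$ and equal to $\gamma_i$ on $B'$.
\end{proof}

Projective maps do not have the contraction property used in~\cite{MW}. We use transvections instead. Given a homeomorphism $a$ of $S^n$, call an orthogonal pair of unit vectors $(q,\ell)$ \emph{good} if $a$ commutes with $\Phi_ka\Phi_k^{-1}$ for all terms of some sequence
\[ \Phi_k(z)=z+N_k\langle\ell_k,z\rangle q_k,\qquad q_k\perp\ell_k,\quad (q_k,\ell_k)\to(q,\ell),\quad N_k\to+\infty. \]
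Then $a$ also commutes with $\Phi_k^{-1}a\Phi_k$, so the four pairs $(\pm q,\pm\ell)$ are good.

\begin{lemma}\label{lem:transvection}
Let $O\subset S^n$ be open. Suppose that for each $q\in O$, the set of $\ell$ such that $(q,\ell)$ is good has nonempty interior in the unit sphere of $q^\perp$. Then $a(q)=\pm q$ for all $q\in O$.
\end{lemma}

\begin{proof}
Suppose $a(q)\neq\pm q$. After moving $q$ slightly, we may assume that either $a(-q)\neq\pm q$, or $a(z)=\pm z$ for all $z$ near $-q$. Choose a good pair $(q,\ell)$ with $\langle\ell,a(q)\rangle>0$, and in the first case also with $\langle\ell,a(-q)\rangle\neq0$. Let $P_\pm$ be the open hemispheres where $\pm\langle\ell,\cdot\rangle>0$. Locally uniformly on $P_\pm$, we have $\Phi_k\to\pm q$ and $\Phi_k^{-1}\to\mp q$.

Put $a_k=\Phi_ka\Phi_k^{-1}$. For $z\in P_-$ we get $a_k(z)\to q$. For $z\in P_+$, the sequence $a_k(z)$ tends to $q$ or $-q$ in the first case, and eventually lies in $\{\pm z\}$ in the second. Choose $z\in P_-$ such that $z'=a(z)$ lies in $P_+\cup P_-$ and differs from $\pm a(q)$. Then
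\[ a(q)=\lim a(a_k(z))=\lim a_k(z')\in\{\pm q,\pm z'\}, \]
a contradiction.
\end{proof}

Fix a finite set of rational rotations that contains the identity and generates a dense subgroup, hence a dense subsemigroup, of $\SO(n)$. Fix also a finite $\frac14$-net of $B_1$ made of rational points. Let $\cS\subset L$ be the semigroup generated by the maps
$(x,x_0)\mapsto(\tfrac14Rx,\ x_0+\langle c,x\rangle)$,
with $R$ in the first set and $c$ in the second. A word of length $k$ has the form
\begin{equation}\label{eq:gamma}
\gamma(x,x_0)=(4^{-k}Rx,\ x_0+\langle c,x\rangle),
\end{equation}
where $R=R_k\cdots R_1$ and $c=c_1+\frac14R_1^{-1}c_2+\frac1{16}(R_2R_1)^{-1}c_3+\cdots$. Choosing first the $R_i$, and then the $c_i$ one after the other, we see that \emph{every point of $\SO(n)\times B_1$ is a limit of such pairs $(R,c)$ with $k\to\infty$.}

The generators of $\cS$ map $B_{1/2}$ into $B_{1/4}$. Their transposes are similarities of $\R^n$ that map $B_2$ into $B_{3/2}$. Let $\tau$ be the translation of $\R^n$ by $2e_1$, and let $\iota$ be the rotation of $S^n$ that changes the signs of $x_1$ and $x_0$.

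The \emph{base system} $\cE_0$ has unknowns $a$ and $b$, with $b=a^2$. It contains two instances of Lemma~\ref{lem:finite}. The first is for $a$, the generators of $\cS$ and $B_{1/2}$, and gives a set of words $\cH_1$. The second is for $b$, the transposed generators and $B_2$, and gives $\cH_2$. The remaining equations are
\[ \cH_1\text{ commutes with }\tau\cH_1\tau^{-1},\qquad b\text{ commutes with }\iota\cH_2\iota^{-1}. \]
Let $X_0$ be the vector field equal to $e^{-1/(1-4|x|^2)}\partial_1$ for $|x|<\frac12$ and to zero elsewhere. Lemma~\ref{lem:finite}(2) gives a smooth solution of $\cE_0$ with $a=\exp(X_0/2)$. We fix one and call it \emph{standard}. A solution of a system containing $\cE_0$ is \emph{normalized} if $b\neq\id$ and $\Supp(b)\subset B_1$.

\begin{proposition}\label{prop:base}
Consider solutions of $\cE_0$ by homeomorphisms.
\begin{enumerate}
\item If $b\neq\id$, then the solution or its conjugate by $-\id$ is normalized.
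\item In a normalized solution, any homeomorphism commuting with $\cH_2$ is the identity on $B_1$.
\item If each coefficient is replaced by its inverse transpose, then every solution has $b=\id$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\gamma\in\cS$ the map $a$ commutes with $\Phi a\Phi^{-1}$, where $\Phi=\gamma^{-1}\tau\gamma$. In the notation \eqref{eq:gamma},
\[ \Phi(z)=z+2\cdot4^k\langle\hat c,z\rangle\hat e,\qquad \hat c=(c,1),\quad \hat e=(e,-\langle c,e\rangle),\quad e=R^{-1}e_1. \]
Hence every orthogonal pair $(q,\ell)$ with $\ell$ in a cap is good. By Lemma~\ref{lem:transvection}, $a$ preserves $\{\pm q\}$ for each $q$ in the band. So $b$ is the identity on the band, and preserves each cap.

If $b\neq\id$, we may assume after conjugation by $-\id$ that $b$ is nontrivial on $B_1$. Let $g$ commute with $\cH_2$. Then $g$ preserves the support of $\gamma^Tb(\gamma^T)^{-1}$ for each $\gamma\in\cS$. This support lies in $\pm\gamma^T(B_1)$ and meets $\gamma^T(B_1)$, which is the ball of radius $4^{-k}$ about $c$. In the limit we get $g(q)=\pm q$ for all $q\in B_1$. Taking $g=\iota^{-1}b\iota$ shows that $b$ is the identity on $-B_1$, which is (1). The supports just considered then lie in $\gamma^T(B_1)$, and the same argument gives (2).

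For (3), the maps $\Phi$ become $z\mapsto z-2\cdot4^k\langle\hat e,z\rangle\hat c$. Lemma~\ref{lem:transvection} now shows that $b$ is the identity on the caps. The group $\langle\cH_2\rangle$ now contains $\gamma^{-1}b\gamma$ for all $\gamma\in\cS$. When $k\to\infty$ and $(R,c)$ converges, $\gamma^{-1}$ converges uniformly on the closed band to
\[ (x,x_0)\mapsto(R^{-1}x,-\langle c,R^{-1}x\rangle)\in\hat c^\perp. \]
Suppose $b\neq\id$. Given $c\in B_1$ and a point $q$ of the great sphere $\hat c^\perp$, a suitable choice of $R$ gives elements of $\langle\cH_2\rangle$ whose supports accumulate at $q$, and only on $\hat c^\perp$. So $\iota^{-1}b\iota$ maps each of these great spheres into itself. For $q$ in the band, those that contain $q$ intersect in $\{\pm q\}$. Thus $b(q)=\pm q$ on the whole sphere, and $b=\id$ by connectedness, a contradiction.
\end{proof}

\begin{corollary}\label{cor:local}
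Let $K\subset S^n$ be compact, let $K'$ be a neighborhood of $K$, and let $w_1,w_2$ be words. There are finitely many equations which imply $w_1=w_2$ on $K$ in every normalized solution, and which hold whenever $\cE_0$ is given its standard solution and $w_1=w_2$ on $K'$.
\end{corollary}

\begin{proof}
Cover $K$ by finitely many balls $\lambda(B_1)$ with $\lambda\in L$ and $\lambda(B_2)\subset K'$. Require $w_2^{-1}w_1$ to commute with each $\lambda\cH_2\lambda^{-1}$.
\end{proof}

From now on every system contains $\cE_0$, and we allow equations of the form ``$w_1=w_2$ on $K$''. The solutions we construct will extend the standard one, and will satisfy each such equation on a neighborhood of $K$ fixed in advance.

\section{From systems to groups}\label{sec:groups}

We use the following known results. Put $\Lambda=\SL_{n+1}(\Z)$, a finitely presented perfect group.

\begin{theorem}[Brown--Rodriguez Hertz--Wang {\cite[Theorem 1.1]{BRW}}]\label{thm:BRW}
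For $s>1$, every $C^s$ action of $\Lambda$ on $S^n$ with infinite image is $C^s$ conjugate to the projective action, possibly precomposed with the inverse transpose automorphism.
\end{theorem}

A homeomorphism of $S^n$ that commutes with a finite index subgroup of $\Lambda$ is $\pm\id$, because it preserves the fixed sets of transvections, hence all rational great spheres; see~\cite{ENB}. In particular the conjugacy is unique up to sign, and the theorem holds for $s=\infty$.

The group of smooth diffeomorphisms of a connected manifold that are compactly isotopic to the identity is simple~\cite{Thu}. Given a finite open cover of $S^n$, every element of $G$ close to the identity is a product of diffeomorphisms compactly isotopic to the identity in the sets of the cover, one for each set~\cite[Chapter 2]{Ban}.

\begin{lemma}\label{lem:frag}
Let $D_1,\dots,D_m$ be closed round balls whose interiors cover $S^n$. There is $N$ such that every $f\in G$ is a product of $N$ blocks $g_1\cdots g_m$, with $g_i\in G$ supported in $D_i$.
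\end{lemma}

\begin{proof}
By fragmentation, such an $N$ exists for any finite set of maps isotopic to the identity. Let $z$ be the center of $D_1$, let $D'$ be a smaller concentric ball, and fix $\kappa$ isotopic to the identity with $\kappa(S^n\smallsetminus D')\subset D_1$. After composing $f$ with one of finitely many rotations, $f(z)$ lies in the interior of $D_1$. After composing with a map supported in $D_1$, $f$ is the identity near $z$. After conjugating by another such map, it is the identity on $D'$. Then $\kappa f\kappa^{-1}$ is supported in $D_1$.
\end{proof}

\begin{proposition}\label{prop:group}
Let $\cE$ be a system, some of whose unknowns are declared \emph{local}, and let $K\subset\R^n$ be compact. There is a finitely presented group $\Gamma$, with the unknowns among its generators, such that:
\begin{enumerate}
\item for $1<s\leqslant\infty$, every non-abelian $C^s$ action of $\Gamma$ on $S^n$ is $C^s$ conjugate to one in which the unknowns form a normalized solution of $\cE$;
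\item for $1\leqslant s\leqslant\infty$, a $C^s$ solution of $\cE$ extending the standard one extends to a non-abelian $C^s$ action of $\Gamma$, provided that the local unknowns are supported in $K$ and the others are smooth.
\end{enumerate}
\end{proposition}

\begin{proof}
We build the presentation in three steps.

First, take a finite presentation of $\Lambda$. Write the coefficients of $\cE$ as products of squares of rational matrices $q$ of positive determinant. For each $q$ add a generator, and add the relations that give $q\lambda q^{-1}$ as an element of $\Lambda$, for $\lambda$ in a finite generating set of the finite index subgroup $\Lambda\cap q^{-1}\Lambda q$. Then add the unknowns and equations of $\cE$.

Second, choose $g\in\Lambda$ and a closed ball $B$ that $g$ maps into its interior. Choose noncommuting $c,c'\in G$, isotopic to the identity and supported in $g^{-1}(B)\smallsetminus B$. Add generators for $c$ and $c'$, and the generators and relations of Lemma~\ref{lem:finite} for the single map $g$ and the element $gcg^{-1}$. Add the relations saying that $c'$ commutes with the resulting set $\cH$. Then $c'$ commutes with $g^kcg^{-k}$ for all $k\geqslant2$, so $[c,c']=1$ in any quotient where $g$ has finite order. By simplicity, each generator of $\Lambda$ is a product of conjugates in $G$ of $[c,c']^{\pm1}$, and also a product of conjugates of the standard $b^{\pm1}$. Add the conjugating elements as generators and these identities as relations. Now $\Lambda$ is trivial in any quotient where it is finite or where $b=1$.

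Third, take balls $D_i$ as in Lemma~\ref{lem:frag}, each inside an open hemisphere. Write each generator so far, except the local unknowns, as a product of $N$ blocks of new generators. The group is then generated by letters $y$, each with an assigned compact set $K_y\in\{K,D_1,\dots,D_m\}$. For each pair $y,y'$ there is $\lambda\in\Lambda$ with $\lambda(K_y)\cap K_{y'}=\emptyset$. Indeed, the powers of an integral transvection contract $K_y$ to the ray of a primitive integer vector, and $\Lambda$ acts transitively on these rays. Add the relation $[\lambda y\lambda^{-1},y']=1$. Now any quotient in which $\Lambda$ is trivial is abelian.

Statement (2) holds by construction. For (1), in a non-abelian action $\Lambda$ has infinite image and $b\neq\id$. Conjugate the action using Theorem~\ref{thm:BRW}. By the remark on centralizers, either each generator $q$ acts as $\pm q$, or each acts as $\pm(q^T)^{-1}$. So either all the coefficients act as themselves, or all act as their inverse transposes. Proposition~\ref{prop:base}(3) excludes the second case, and Proposition~\ref{prop:base}(1) finishes the proof.
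\end{proof}

\section{Proof of Theorem~\ref{thm:reg}: functions of one variable}\label{sec:functions}

\subsection{Functional equations}
A \emph{functional system} has finitely many unknown functions $u=(u_1,\dots,u_p)$ on $[-1,1]$, and finitely many equations
\[ P\big(x,u(x),u(\mu(x))\big)=0\qquad(x\in J). \]
In each equation, $P$ is a rational polynomial, $J\subset[-1,1]$ is a closed interval with rational endpoints, and $\mu$ is an increasing M\"obius map with rational coefficients such that $\mu(J)\subset[-1,1]$. Solutions are required to be continuous. For a large integer $N$, an \emph{$N$-solution} is a tuple of functions on $\R$, of $C^1$ norm at most $N$, that satisfies each equation on the $1/N$-neighborhood of its interval.

In this section we write points of $\R^n$ as $(x,y)\in\R\times\R^{n-1}$, and $e_1,e_2,\dots$ is the standard basis of $\R^{n-1}$.

\begin{proposition}\label{prop:functions}
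Given a functional system and $N$, there are a rational $\varepsilon>0$, a system $\cE$, and words $g_i,S_i$ with the following properties.
\begin{enumerate}
\item For each normalized $C^s$ solution of $\cE$, $s\geqslant1$, there is a $C^s$ solution $u$ of the functional system such that, on $[-1,1]^n$,
\[ g_i(x,y)=(x+\varepsilon u_i(x),y),\qquad S_i(x,y)=(x,y+u_i(x)e_1). \]
\item Each $N$-solution $u$ of class $C^s$ comes from a $C^s$ solution of $\cE$ extending the standard one, in which these formulas hold on $[-\frac32,\frac32]^n$. The unknowns outside $\cE_0$ are supported in a fixed compact subset of $\R^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q=[-T,T]^n$, where the large integer $T$ will be chosen last.

\smallskip\noindent\emph{Maps of the first coordinate.}
Let $\delta(x,y)=(x,y/4)$ and $\tau_j(x,y)=(x,y+e_j)$. Impose on an unknown $g$ the equations
\[ g=\id\text{ on }Q\cap\{|x|\geqslant5\},\qquad g\delta=\delta g\text{ on }Q,\qquad g\tau_j=\tau_jg\text{ on }Q\cap\{y=0\}. \]
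The fixed set of $\delta$ in $S^n$ is the disjoint union of the great circle $\{y=0\}$ and a great $(n-2)$-sphere. So $g$ embeds the segment $Q\cap\{y=0\}$ in that circle. It is the identity near both ends, so $g(x,0)=(f(x),0)$ for an increasing diffeomorphism $f$ supported in $[-5,5]$. Letting $k\to\infty$ in $g(x,y)=\delta^{-k}g(x,4^{-k}y)$ gives $g(x,y)=(f(x),A(x)y)$ on $Q$, with $A(x)$ linear. The last equations give $A(x)=\id$. We say that $g$ \emph{represents} $f$.

Conversely, an increasing diffeomorphism $f$ supported in $[-4,4]$ is represented by $g(x,y)=(x+\chi(y)(f(x)-x),y)$. Here $\chi$ is a smooth compactly supported function with values in $[0,1]$, equal to $1$ on $[-2T,2T]^{n-1}$.

\smallskip\noindent\emph{Linear identities.}
Let $F$ be a composition of represented maps and of maps $x\mapsto\lambda^2x+\lambda'$ with $\lambda\in\Q^*$ and $\lambda'\in\Q$. Let $W$ be the corresponding word. For $c\in\Q$ put $\sigma_c(x,y)=(x,y+cxe_1)$. Then
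\[ W^{-1}\sigma_cW(x,y)=(x,y+cF(x)e_1), \]
as long as the evaluation of the word stays in $Q$. So an identity $\sum c_iF_i(x)=c_0$ on a compact interval $J$, with rational $c_i$, is an equality of two words on $J\times\{0\}$. All represented maps are supported in $[-5,5]$. Hence, for finitely many identities, the points visited lie in a bounded set that depends neither on the solution nor on $T$. We take $Q$ large enough to contain it.

\smallskip\noindent\emph{Polynomial identities.}
To each unknown function $u$ attach a represented map $f_u$ fixing $\pm3$, and define $u=(f_u-\id)/\varepsilon$ on $[-1,1]$. Linear equations in $1$, $x$ and the unknown functions are then linear identities. Introduce one more represented map $q=\id+\psi$, subject to
\[ \psi(x/4)=\frac{\psi(x)}{16},\quad \psi(x/9)=\frac{\psi(x)}{81}\quad\text{on }[-3,3], \]
and $\psi(x+1)-\psi(x)=(2x+1)/100$ on $[-3,2]$. Since $\log4/\log9$ is irrational, $\psi(x)/x^2$ is constant on each side of $0$. The last equation then gives $\psi(x)=x^2/100$ on $[-3,3]$. Therefore
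\[ q\circ f_u+q\circ f_{-u}-2q=\varepsilon^2u^2/50, \]
and the equation $v=u^2$ is a linear identity too. By polarization, any polynomial equation reduces to linear equations and squares, with auxiliary unknown functions.

Given $\mu$ and $J$, take a represented map $f_\mu$ and require $f_\mu-\id$ to equal an auxiliary function on $J$. A polynomial equation for that function says that $f_\mu=\mu$ on $J$. The equation $v=u\circ\mu$ then becomes the linear identity $f_u\circ f_\mu-f_\mu=\varepsilon v$.

Let $g_i$ represent $f_{u_i}$ and put $S_i=g_i^{-1}\sigma_{1/\varepsilon}g_i\sigma_{-1/\varepsilon}$. For $T$ large in terms of $\varepsilon$, this proves (1). For (2), cut off an $N$-solution and the associated auxiliary functions, so that they are unchanged on $[-\frac32,\frac32]$ and supported in $[-2,2]$. Their $C^1$ norms are bounded in terms of $N$ and the functional system. So for a fixed small $\varepsilon$ all the maps $\id+\varepsilon u$ are diffeomorphisms. Take fixed smooth extensions for $q$ and the $f_\mu$. All the equations then hold on fixed neighborhoods.
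\end{proof}

\subsection{Recurrences and programs}
Let $m(x)=x/(1+x)$, which is translation by $1$ in the coordinate $1/x$. Put $I_0=[\frac47,\frac45]$ and $I_k=m^k(I_0)$. These intervals are disjoint and converge to $0$. Fix a smooth function $\chi$ supported in $(\frac12,1)$ and equal to $1$ near $I_0$.

Consider a \emph{recurrence}, that is, finitely many rational polynomial equations $P(y_k,y_{k+1})=0$ imposed for all $k\geqslant0$ on a sequence $y_k\in\R^d$. We associate with it the functional system with unknowns $E$ and $Y=(Y^1,\dots,Y^d)$ given by $E=1$ on $I_0$ and
\[ 2E\circ m=E,\qquad E^{\deg P}\,P\Big(\frac YE,\frac{2Y\circ m}E\Big)=0\qquad\text{on }[0,\tfrac45]. \]
In any solution, and for each $x\in I_0$, the sequence $y_k(x)=2^kY(m^k(x))$ satisfies the recurrence. Initial conditions can be imposed by equations on $I_0$.

Conversely, let $y_k$ be functions on $[\frac12,1]$ that satisfy the recurrence and the initial conditions, and whose $C^s$ norms grow at most polynomially in $k$. (For $s=\infty$ we ask this of each derivative.) Each derivative of $m^{-k}$ on $m^k([\frac12,1])$ grows polynomially. So
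\[ E=\sum_{k\geqslant0}2^{-k}\chi\circ m^{-k},\qquad Y=\sum_{k\geqslant0}2^{-k}(\chi y_k)\circ m^{-k} \]
form an $N$-solution of class $C^s$. The number $N$ depends only on the polynomial bound for the $C^1$ norms.

A \emph{program} has finitely many states and finitely many integer registers, with given initial values. At each step it guesses a fixed number of bits, and tests its registers for equality with each other and with zero. According to the results and its state, it changes state and replaces each register by a register or by zero, plus a constant in $\{0,\pm1\}$. Runs never stop. Such programs include counter machines, so they can carry out any algorithm~\cite{Min}. At time $k$ the registers are $O(k)$.

The runs of a program are described by a recurrence with initial conditions; compare~\cite{PSW}. A guessed bit satisfies $\beta(1-\beta)=0$. The outcome $\zeta\in\{0,1\}$ of a test ``$d=0$'' is given by $d\zeta=0$ and $\zeta+d\eta=1$, where $\eta$ is auxiliary and can be taken in $[-1,1]$. The updates are polynomial, by interpolation on the finite set of states, bits and outcomes. In a solution of the associated functional system the guessed bits are continuous in $x\in I_0$. So the run does not depend on $x$.

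\begin{lemma}\label{lem:pin}
Let $w\colon\R\to\R$ be computable, compactly supported and $C^1$. There is a functional system with an unknown $u$ such that $u=w$ on $[-1,1]$ in every solution. For some $N$ it has an $N$-solution with $u=w$, which is of class $C^s$ whenever $w$ is.
\end{lemma}

\begin{proof}
Consider the quadruples of integers $(\alpha,\beta,\rho,d)$, with $\rho,d>0$, for which the closed disc of center $(\alpha/d,\beta/d)$ and radius $2\rho/d$ misses the graph of $w$. They are recursively enumerable. Take a deterministic program with four registers that always hold such a quadruple, and that hold each one at some time. Add to its recurrence real coordinates $\xi,\omega,h$, with
\[ \xi_{k+1}=\xi_k,\qquad\omega_{k+1}=\omega_k,\qquad (d_k\xi_k-\alpha_k)^2+(d_k\omega_k-\beta_k)^2-\rho_k^2=h_k^2. \]
Impose $\xi_0(x)=\lambda(x)$ and $\omega_0(x)=u(\lambda(x))$, where $\lambda$ is the increasing affine map from $I_0$ onto $[-1,1]$.

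In any solution the graph of $u$ misses all the open discs of center $(\alpha/d,\beta/d)$ and radius $\rho/d$. These cover the complement of the graph of $w$, so $u=w$. Conversely, for $u=w$ the left side of the last equation is at least $3$. Its positive square root is as regular as $w$, with norms growing polynomially in $k$.
\end{proof}

\subsection{Critical regularity}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Apply Lemma~\ref{lem:pin}, then Proposition~\ref{prop:functions}, then Proposition~\ref{prop:group} with the unknowns outside $\cE_0$ declared local. If $w$ is $C^s$, the resulting group has a non-abelian $C^s$ action. Conversely, take a non-abelian $C^s$ action with $s>1$. After a $C^s$ conjugacy, some element acts on $[-1,1]^n$ as $(x+\varepsilon w(x),y)$. So $w$ is $C^s$.
\end{proof}

\begin{lemma}\label{lem:upper}
The statement ``$\Gamma$ has a non-abelian $C^s$ action on $S^n$ for some $s>q$'' is $\Sigma^0_2$ in a finite presentation of $\Gamma$ and a rational $q\geqslant1$.
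\end{lemma}

\begin{proof}
The statement holds if and only if there are a non-integer rational $s>q$ and an integer $C$ with the following property. There is an action in which the generators and their inverses have $C^s$ norm at most $C$, and some commutator of two generators moves a point by at least $1/C$.

Record a map by its derivatives of order less than $s$ at the rational points of fixed charts. Express the bound on the norm by bounds on these numbers and by the Taylor inequalities between pairs of rational points. The tuples of maps with this bound then form an effectively compact set, on which evaluation is computable. The relations, the sign of the Jacobians and the lower bound on a commutator are effectively closed conditions. Nonemptiness of an effectively compact set is a $\Pi^0_1$ statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectrum}]
A real number is the lower limit of a computable sequence of rationals if and only if the set of rationals below it is $\Sigma^0_2$~\cite{ZW}. So Lemma~\ref{lem:upper} gives necessity. Conversely, let $r=\liminf q_j$, where we may assume $q_j\geqslant1$. Apply Theorem~\ref{thm:reg} to
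\[ w(x)=\chi_0(x)\sum_{j\geqslant1}j^{-2}\,2^{-jq_j}\sin(2^{j+1}\pi x), \]
with $\chi_0$ smooth, computable, supported in $(-1,1)$ and equal to $1$ on $[-\frac23,\frac23]$. The series converges in $C^1$, and in $C^s$ for $s<r$. Its Fourier coefficients show that it is not $C^s$ for $s>r$. If $r$ is computable we can take all $q_j\geqslant r$, and then the series converges in $C^r$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: reconstruction}\label{sec:main}

In this section all solutions are smooth.

\subsection{Three lemmas}
A recurrence imposes only closed conditions on a run. Smoothness lets us also require that something happens infinitely often. Consider a program with a nondecreasing register $\theta$ that starts at $2$, and with a distinguished guessed bit $u_k$. Call a run \emph{accepting} if $\theta_k\to\infty$.

\begin{lemma}\label{lem:accept}
There are a functional system with an unknown $U$, and an integer $N$, such that every smooth solution has $U=2^{-k}u_k$ on each $I_k$ for some accepting run. Every accepting run arises in this way from a smooth $N$-solution.
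\end{lemma}

\begin{proof}
Add to the recurrence of the program a clock, and a real coordinate $z$ with
\[ z_0=1,\qquad (k+1+\theta_k)z_{k+1}=(k+1)z_k. \]
Then $0<z_k\leqslant2/(k+1)^2$, and $z_k$ decays faster than every power of $k$ if and only if $\theta_k\to\infty$. Let $U$ and $Y^z$ be the unknown functions attached to $u$ and $z$. Add an unknown $Z$ with $EZ=Y^z$ on $[0,\frac45]$ and $w_-Z=0$ on $[-1,1]$. Here $w_-$ is a smooth function prescribed by Lemma~\ref{lem:pin}, positive on $(-1,0)$ and zero elsewhere.

In a smooth solution $Z$ vanishes on $[-1,0]$, so it is flat at $0$. As $Z=z_k$ on $I_k$, which lies within $1/k$ of $0$, the run is accepting. Conversely, for an accepting run take $Z=\sum z_k\,\chi_1\circ m^{-k}$, where $\chi_1$ is smooth, supported in $(\frac12,1)$ and equal to $1$ on $\Supp(\chi)$. This function is smooth. Its $C^1$ norm is bounded independently of the run, because the derivative of $\chi_1\circ m^{-k}$ is $O((k+1)^2)$.
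\end{proof}

We return to coordinates $x_1,\dots,x_n$ on $\R^n$. Let $u$ be an unknown function. Conjugating the words of Proposition~\ref{prop:functions} by signed permutation matrices gives words that act on $[-1,1]^n$ by $x_l\mapsto x_l+\varepsilon u(x_l)$, or by $x_l\mapsto x_l\pm u(x_i)$ for given $i\neq l$, and fix the other coordinates.

\begin{lemma}\label{lem:vanish}
For an unknown $g$, there are equations which imply in every normalized solution that $\Supp(g)\subset[-1,1]^n$ and that $u(x_i)$ vanishes on $\Supp(g)$. They hold in the solutions of Proposition~\ref{prop:functions}(2) whenever $\Supp(g)\subset[-\frac9{10},\frac9{10}]^n$ and $u(x_i)$ vanishes on $\Supp(g)$.
\end{lemma}

\begin{proof}
Require $g=\id$ outside $(-1,1)^n$, and require $g$ to commute with a shear $S\colon x_l\mapsto x_l\pm u(x_i)$. The set of points moved by $g$ is then $S$-invariant and lies in the cube, whereas the orbit of a point with $u(x_i)\neq0$ leaves the cube. Conversely, if $u(x_i)$ vanishes on $\Supp(g)$ then $S$ is the identity there, and commutes with $g$.
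\end{proof}

Let $t(x_1,\dots,x_n)=(m(x_1),\dots,m(x_n))$. Using the represented map $f_m$ from the proof of Proposition~\ref{prop:functions}, we have a word equal to $t$ on $[0,1]^n$, and on a fixed neighborhood in the solutions we construct. Put $\Delta=I_0^n$ and $\Delta_k=t^k(\Delta)$. \emph{On $\Delta$ we always use the coordinates $1/x_1,\dots,1/x_n$.} In these coordinates $\Delta$ is a cube and $t$ is a translation.

We would like to place a copy of a diffeomorphism in every $\Delta_k$, and inspect each copy at one point. Such a product of copies is not even $C^1$. So we place successive square roots instead. Roots are stored along a sequence of domains in a similar way in the study of distortion elements~\cite{Avi}.

\begin{lemma}\label{lem:roots}
Let $h_k$, $k\geqslant0$, be diffeomorphisms of $\Delta$ with $h_{k+1}^2=h_k$ and $\sum\|h_k-\id\|_{C^1}<\infty$. Then $2^k(h_k-\id)$ converges uniformly to a continuous vector field $X'$. If $X'$ is smooth and supported in the interior of $\Delta$, then $h_0=\exp(X')$.
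\end{lemma}

\begin{proof}
Put $d_k=2^k(h_k-\id)$. Then $2d_k=d_{k+1}+d_{k+1}\circ h_{k+1}$, so
\[ \|d_k-d_{k+1}\|_\infty\leqslant\|h_{k+1}-\id\|_{C^1}\|d_{k+1}\|_\infty. \]
Hence the sequence $d_k$ is bounded, and then Cauchy. We have $h_k=\id+2^{-k}X'+o(2^{-k})$ uniformly. If $X'$ is smooth, the convergence of Euler's method gives $h_0=h_k^{2^k}\to\exp(X')$.
\end{proof}

\subsection{Recognizing flows}
Call a vector field \emph{admissible} if it is the image of $X_0$ under an element of $G$ and is supported in the interior of $\Delta$. The set where such a field is nonzero is connected. Its time one map is conjugate to the standard $b$.

\begin{proposition}\label{prop:flows}
Let $\mathcal A$ be an effectively analytic set of $M$-tuples of admissible vector fields. There is a system with unknowns $f_1,\dots,f_M$ such that in every normalized smooth solution
\[ (f_1,\dots,f_M)=(\exp X_1,\dots,\exp X_M)\quad\text{for some }X\in\mathcal A. \]
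Every $X\in\mathcal A$ arises from a smooth solution extending the standard one.
\end{proposition}

\begin{proof}
We describe a program, some auxiliary functions and the equations. Then we check the two assertions.

\smallskip\noindent\emph{The program.}
A \emph{query} is a triple $(j,z,\Omega)$, where $1\leqslant j\leqslant M$, $z$ is a rational interior point of $\Delta$, and $\Omega\subset\R^n$ is a rational open box. It is \emph{true for $X$} if $X_j(z)\in\Omega$. List the queries computably, so that each appears infinitely often. Let $\sigma(X)\in\{0,1\}^\N$ record which terms of the list are true for $X$. The set $\sigma(\mathcal A)$ is $\Sigma^1_1$. By the normal form theorem~\cite{Mos}, it is the projection of the set of infinite branches of a computable tree on $\{0,1\}\times\N$.

With two extra registers the program maintains the sequence $\nu(k)$ that runs through $0;\,0,1;\,0,1,2;\dots$. The \emph{query of time $k$} is term number $\nu(k)$ of the list. The program works in stages $e=0,1,2,\dots$. At stage $e$ it guesses a pair $(\sigma_e,n_e)$, and checks that the pairs guessed so far form a node of the tree. If they do not, it idles forever. If they do and $\sigma_e=1$, it waits for a time $k$ with $\nu(k)=e$ and $u_k=1$. It then increases $\theta$ and goes to the next stage. Let $U$ be given by Lemma~\ref{lem:accept}.

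\smallskip\noindent\emph{Auxiliary functions.}
For $k\geqslant1$, let $(j,z,\Omega)$ be the query of time $k$. Choose computably a closed rational cube $W_k$ in the interior of $\Delta$, centered at $z$ and of side at most $4^{-k}$. Put
\[ W'_k=(z+2^{-k}\overline\Omega)\cap\Delta. \]
In the coordinates $x_i$, the sets $t^kW_k$ and $t^kW'_k$ are products of intervals $W_{k,i}$ and $W'_{k,i}$ contained in $I_k$. Use Lemma~\ref{lem:pin} to prescribe smooth computable functions with the following properties, for $1\leqslant i\leqslant n$ and $1\leqslant j\leqslant M$.
\begin{itemize}
\item The zero sets of $w_0$ and $w_1$ in $[-1,1]$ are $I_0$ and $\{0\}\cup\bigcup_{k\geqslant1}I_k$.
\item The zero set of $\alpha_i$ in $I_k$ is $W_{k,i}$.
\item The zero set of $\alpha'_{ij}$ in $I_k$ is $W'_{k,i}$ if the query of time $k$ has first entry $j$, and is all of $I_k$ otherwise.
\item The function $\beta_i$ vanishes outside the middle thirds of the $W_{k,i}$. On each middle third it is not identically zero, and $|\beta_i|\leqslant\min_l|W_{k,l}|/(3n)$.
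\end{itemize}
Sums of bump functions with computably small coefficients will do.

Fix $l\in\{1,2\}$. Start with the map $x_l\mapsto x_l+\varepsilon\beta_l(x_l)$, and take successive commutators with the $n-1$ shears $x_l\mapsto x_l\pm\beta_i(x_i)$, $i\neq l$. Call the result $P_l$. It preserves each line in the direction $x_l$, and is trivial on that line if some $\beta_i(x_i)$ vanishes. So
\begin{equation}\label{eq:probe1}
\alpha_i(x_i)\text{ vanishes on }\Supp(P_l)\text{ for all }i\neq l.
\end{equation}
On a line, the commutator of a nontrivial compactly supported map with a nontrivial translation is nontrivial and compactly supported. Together with the bounds on the $\beta_i$, this shows that $\Supp(P_l)\subset[-\frac9{10},\frac9{10}]^n$ and that
\begin{equation}\label{eq:probe2}
\emptyset\neq\Supp(P_l)\cap\Delta_k\subset t^kW_k\qquad(k\geqslant1).
\end{equation}
We also write $P_l$ for the corresponding word. It agrees with this map on each $\Delta_k$ in any normalized solution, and near $[0,1]^n$ in the solutions we construct.

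\smallskip\noindent\emph{The equations.}
Apply Proposition~\ref{prop:functions} to the union of the functional systems above, with the products $U\alpha'_{ij}$ as further unknowns. For each $j$, add unknowns $f_j,c_j,H_j$, and $V_{jl},V'_{jl}$ for $l=1,2$. Impose the following, by Lemma~\ref{lem:vanish} and Corollary~\ref{cor:local}.
\begin{itemize}
\item[(a)] $f_j=c_jbc_j^{-1}$.
\item[(b)] For all $i$, $w_0(x_i)$ vanishes on $\Supp(f_j)$ and $w_1(x_i)$ vanishes on $\Supp(H_j)$.
\item[(c)] $H_j^2\,t=t\,H_jf_j$ on $[0,1]^n$.
\item[(d)] $H_jP_lH_j^{-1}=V_{jl}V'_{jl}$ on $[0,1]^n$.
\item[(e)] $(U\alpha'_{ij})(x_i)$ vanishes on $\Supp(V_{jl})$ for all $i$, and $\alpha_i(x_i)$ vanishes on $\Supp(V'_{jl})$ for all $i\neq l$.
\end{itemize}

\smallskip\noindent\emph{Each $X\in\mathcal A$ gives a solution.}
Put
\[ f_j=\exp(X_j),\qquad H_j=\prod_{k\geqslant1}t^k\exp(2^{-k}X_j)\,t^{-k}. \]
The map $H_j$ is smooth, since conjugation by $t^k$ costs only a power of $k$ in each derivative. So (a), (b) and (c) can be satisfied. If the query $(j,z,\Omega)$ is true for $X$, then
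\begin{equation}\label{eq:window}
\exp(2^{-k}X_j)(W_k)\subset W'_k
\end{equation}
at all sufficiently large times $k$ with this query. Choose a branch of the tree above $\sigma(X)$, and let the program guess it. Whenever the program waits, set $u_k=1$ at one time $k\geqslant1$ with $\nu(k)=e$ for which \eqref{eq:window} holds. Set $u_k=0$ at all other times. This run is accepting.

Let $V_{jl}$ equal $H_jP_lH_j^{-1}$ on $\bigcup_{k\geqslant1}\Delta_k$ and the identity elsewhere. The map $H_jP_lH_j^{-1}$ is the identity near each $\partial\Delta_k$. It is also the identity on the negative orthant, hence infinitely tangent to the identity at the origin. So $V_{jl}$ is a smooth diffeomorphism. Define $V'_{jl}=V_{jl}^{-1}H_jP_lH_j^{-1}$, which equals $P_l$ outside the $\Delta_k$ and is the identity on them. Then (d) holds. Condition (e) follows from \eqref{eq:probe1}, \eqref{eq:probe2} and \eqref{eq:window}.

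\smallskip\noindent\emph{Each normalized solution comes from $\mathcal A$.}
By Lemma~\ref{lem:accept} the solution determines an accepting run. The program completes every stage, so its guesses form a branch. Hence $(\sigma_e)=\sigma(X)$ for some $X\in\mathcal A$. Every query true for $X$ is then the query of arbitrarily large times $k$ with $u_k=1$.

Fix $j$. By (b), $f_j$ is supported in $\Delta$, while $H_j$ is the identity on $\Delta$ and preserves each $\Delta_k$. Let $h_0=f_j|_\Delta$, and $h_k=t^{-k}H_jt^k|_\Delta$ for $k\geqslant1$. By (c), $h_{k+1}^2=h_k$. The map $H_j$ is the identity on the negative orthant, so it is infinitely tangent to the identity at the origin. Therefore $\|h_k-\id\|_{C^1}$ decays faster than every power of $k$. Let $X'$ be the vector field given by Lemma~\ref{lem:roots}.

Let $(j,z,\Omega)$ be true for $X$, and fix $l\in\{1,2\}$. Let $k$ run through the times with this query and with $u_k=1$. By \eqref{eq:probe2} there is $z_k\in W_k$ such that $P_l$ moves $t^k(z_k)$. By (d), the point $t^kh_k(z_k)$ is moved by $V_{jl}$ or by $V'_{jl}$. By (e), in the first case $h_k(z_k)\in W'_k$. In the second case, the $i$-th coordinates of $h_k(z_k)$ and $z$ differ by at most $4^{-k}$ for all $i\neq l$. Now $2^k(z_k-z)\to0$, so $2^k(h_k(z_k)-z)\to X'(z)$. We conclude that
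\[ X'(z)\in\overline\Omega\qquad\text{or}\qquad X'(z)\text{ lies on the $l$-th coordinate axis}. \]
Using both values of $l$ gives $X'(z)\in\overline\Omega\cup\{0\}$. Shrinking $\Omega$ gives $X'(z)\in\{X_j(z),0\}$ at all rational interior points, and so everywhere by continuity.

The set $\{X_j\neq0\}$ is connected, so either $X'=X_j$ or $X'=0$. By Lemma~\ref{lem:roots}, $f_j=\exp(X_j)$ or $f_j=\id$. The second case is excluded by (a), since $b\neq\id$.
\end{proof}

\subsection{Conclusion}

\begin{lemma}\label{lem:product}
There are $\lambda_1,\dots,\lambda_M\in L$ such that every element of $G$ close enough to the identity has the form
\begin{equation}\label{eq:product}
\prod_{j=1}^M\lambda_j\exp(X_j)\lambda_j^{-1},\qquad X_j\text{ admissible}.
\end{equation}
\end{lemma}

\begin{proof}
Finitely many $L$-translates of the interior of $\Delta$ cover $S^n$. By fragmentation, it suffices to treat the group $G_\Delta$ of diffeomorphisms compactly isotopic to the identity in this open cube. This group is simple, and every conjugation invariant norm on it is bounded~\cite{BIP}. The set of time one maps of admissible fields is invariant under conjugation in $G_\Delta$. It is symmetric, because a half turn sends $X_0$ to $-X_0$. So every element of $G_\Delta$ is a product of boundedly many such maps. The identity is a product of two of them. It is also a product of an odd number of them, since $G_\Delta$ has no subgroup of index two. We can therefore pad all the products to the same length.
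\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity was noted in the introduction. Let $A\subset G^p$ be conjugation invariant and effectively analytic.

For $k\geqslant1$, let $\mathbf u^k$ be the tuple consisting of $\exp(X_0/k)$ and the rotations by angle $1/k$ in the coordinate planes of $\R^{n+1}$. These rotations generate a dense subgroup of $\SO(n+1)$, whose centralizer among homeomorphisms is $\{\pm\id\}$. The map $-\id$ does not commute with $\exp(X_0/k)$. So $\mathbf u^k$ has trivial centralizer. Its entries tend to the identity as $k\to\infty$. Put
\[ A^\sharp=\{(\mathbf u^k,\ g_1\mathbf u^kg_1^{-1},\dots,\ g_p\mathbf u^kg_p^{-1})\mid k\geqslant1,\ (g_1,\dots,g_p)\in A\}. \]
Let $\mathcal A$ be the set of tuples of admissible fields, with one block of $M$ fields for each entry above, whose products \eqref{eq:product} form an element of $A^\sharp$. This set is effectively analytic.

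Take the system given by Proposition~\ref{prop:flows} for $\mathcal A$. The products \eqref{eq:product} are words in its unknowns; group them into tuples $\mathbf v_0,\dots,\mathbf v_p$. Add unknowns $\gamma_1,\dots,\gamma_p$ and the equations $\gamma_i\mathbf v_0\gamma_i^{-1}=\mathbf v_i$.

In a normalized smooth solution we have $\mathbf v_0=\mathbf u^k$ and $\mathbf v_i=g_i\mathbf u^kg_i^{-1}$, for some $k$ and some $(g_i)\in A$. Then $g_i^{-1}\gamma_i$ centralizes $\mathbf u^k$, so $\gamma_i=g_i$. Conversely, let $(g_i)\in A$. For large $k$, Lemma~\ref{lem:product} applies to every entry of $\mathbf u^k$ and of the $g_i\mathbf u^kg_i^{-1}$. This gives a solution with $\gamma_i=g_i$ that extends the standard one.

Let $\Gamma$ be given by Proposition~\ref{prop:group}, with no local unknowns. Every element of $A$ is realized by a non-abelian smooth action of $\Gamma$. Every such action is smoothly conjugate to one that sends $(\gamma_i)$ into $A$. As $A$ is conjugation invariant, $\Gamma$ reconstructs $A$.
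\end{proof}

Corollary~\ref{cor:single} follows, since the smooth conjugacy class of a computable tuple is effectively analytic.

\begin{proof}[Proof of Corollary~\ref{cor:complete}]
The set of presentations in question is $\Sigma^1_1$. Let $T\subset\N$ be $\Sigma^1_1$-complete, and let $(\Gamma,\gamma_1,\gamma_2)$ be finitely presented and reconstruct
\[ \{(f,f^e)\mid f\in G\text{ of infinite order},\ e\in T\}. \]
The quotient of $\Gamma$ by the single relation $\gamma_2=\gamma_1^e$ has a non-abelian smooth action if and only if $e\in T$. This proves completeness.

By Lemma~\ref{lem:upper}, the finite presentations of groups with non-abelian $C^s$ actions for all finite $s$ form an arithmetical set. It contains the $\Sigma^1_1$-complete set just considered, so it must be strictly larger.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Avi} A. Avila, \emph{Distortion elements in $\Diff^\infty(\R/\Z)$}, arXiv:0808.2334.

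\bibitem{Ban} A. Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, 1997.

\bibitem{BRW} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Boundary actions by higher-rank lattices: classification and embedding in low dimensions, local rigidity, smooth factors}, arXiv:2405.16202.

\bibitem{BIP} D. Burago, S. Ivanov and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, in Groups of diffeomorphisms, Adv. Stud. Pure Math. 52 (2008), 221--250.

\bibitem{Cal} D. Calegari, \emph{Dynamical forcing of circular groups}, Trans. Amer. Math. Soc. 358 (2006), 3473--3491.

\bibitem{ENB} M. Escayola and C.-F. Nyberg-Brodda, \emph{Finitely generated groups of diffeomorphisms with prescribed critical regularity in every dimension}, arXiv:2609.12919.

\bibitem{Fil} R. P. Filipkiewicz, \emph{Isomorphisms between diffeomorphism groups}, Ergodic Theory Dynam. Systems 2 (1982), 159--171.

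\bibitem{KK} S.-h. Kim and T. Koberda, \emph{Diffeomorphism groups of critical regularity}, Invent. Math. 221 (2020), 421--501.

\bibitem{KKN} S.-h. Kim, T. Koberda and J. de la Nuez Gonz\'alez, \emph{Elementary equivalence and diffeomorphism groups of smooth manifolds}, arXiv:2507.07427.

\bibitem{KN} T. Koberda and J. de la Nuez Gonz\'alez, \emph{Uniform first order interpretation of the second order theory of countable groups of homeomorphisms}, arXiv:2312.16334.

\bibitem{MW} K. Mann and M. Wolff, \emph{Reconstructing maps out of groups}, arXiv:1907.03024.

\bibitem{Min} M. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{Mos} Y. N. Moschovakis, \emph{Descriptive set theory}, second edition, Amer. Math. Soc., 2009.

\bibitem{PSW} G. Pogudin, T. Scanlon and M. Wibmer, \emph{Solving difference equations in sequences: universality and undecidability}, arXiv:1909.03239.

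\bibitem{Thu} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974), 304--307.

\bibitem{ZW} X. Zheng and K. Weihrauch, \emph{The arithmetical hierarchy of real numbers}, Math. Log. Q. 47 (2001), 51--65.

\end{thebibliography}

\end{document}
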